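\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\zo}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tO}{\tilde{O}}

\begin{document}
\title{Sparsifiability of Boolean CSPs is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A sparsifier of a valued CSP instance is a re-weighted subset of its constraints that approximates the value of every assignment. For a Boolean predicate on two variables, one can read the optimal sparsifier size off the truth table. We show that no effective classification exists once the arity is unrestricted. There is an absolute constant $c_0$ such that, for every rational $c\ge c_0$, no algorithm can decide whether a given Boolean predicate admits sparsifiers with $\tO(n^c/\epsilon^2)$ constraints on $n$ variables. Moreover, every rational $c\ge c_0$ is the exact sparsification exponent of a Boolean predicate, and so is every member of a dense set of transcendental numbers above $c_0$. Over larger alphabets, undecidability holds for every rational $c>1$.
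\end{abstract}

\section{Introduction}

Bencz\'ur and Karger \cite{BK96} proved that all cuts of a weighted graph on $n$ vertices are approximated within $1\pm\epsilon$ by a re-weighted subgraph of near-linear size, and the size was later brought down to $O(n/\epsilon^2)$ \cite{BSS14}. An edge is a constraint $x_u\ne x_v$, so the same question makes sense for every constraint satisfaction problem (CSP) \cite{KK15}. Filtser and Krauthgamer \cite{FK17} answered it for Boolean predicates on two variables: a predicate with exactly one satisfying input requires $\Omega(n^2)$ constraints, and every other predicate needs only $O(n/\epsilon^2)$. They asked for the best bounds for predicates $P:\zo^k\to\zo$.

That question grew into a classification program. Two-variable predicates over any finite alphabet are classified \cite{BZ20}, as are Boolean predicates on three variables \cite{KPS25}; see \cite{BGP26} for four variables. Brakensiek and Guruswami \cite{BG25} showed that the optimal size is given, up to polylogarithmic factors, by an extremal quantity: non-redundancy for unweighted instances, and chain length for weighted ones. What remains is to determine these quantities from the predicate. Over large alphabets every rational exponent $s\ge1$ occurs \cite{BGJLW26}. Much less is known in the Boolean case. The first Boolean predicates with provably non-integral exponents were found only recently \cite{BCG26}, and their exponents are only known to lie in $[11/5,8/3]$ and $[11/5,13/5]$.

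\paragraph{Results.}
We show in Theorem~\ref{thm:main} that this program cannot be completed, even for Boolean predicates. Fix a rational $c\ge c_0$, where $c_0$ is an absolute constant. No algorithm, given the truth table of a Boolean predicate, can distinguish the following two cases.
\begin{itemize}
\item Every weighted instance has an $\epsilon$-sparsifier with $\tO(n^c/\epsilon^2)$ constraints.
\item For some $\eta>0$, there are unweighted instances with $\Omega(n^{c+\eta})$ constraints, none of which can be dropped.
\end{itemize}
The same construction gives Boolean predicates whose exponent is any prescribed rational $c\ge c_0$, and others whose exponent is transcendental. To our knowledge, no non-integral exponent of a Boolean predicate had been determined. Theorem~\ref{thm:alphabets} lowers the threshold of undecidability to any rational $c>1$ when larger alphabets are allowed. We do not settle the case $c=1$.

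The main step turns an entropy inequality into a \emph{Boolean} predicate. Over a large alphabet, one variable can carry a whole tuple of attributes, so the number of variables bounds their joint entropy. This is how Shearer's inequality enters \cite{BGJLW26}. A Boolean variable carries one bit, and nothing obliges an instance to keep related bits together. In Section~\ref{sec:boolean} we recover joint entropies approximately, using implications among the bits. We then show that an instance loses more than it gains by exploiting the approximation. Section~\ref{sec:transfer} makes the resulting exponent depend on the best constant in a given inequality, and Section~\ref{sec:automata} builds inequalities whose best constant encodes an automaton.

Several ingredients have earlier sources. Setting aside constraints that break a simple rule is the conditional non-redundancy method of \cite{BG25}. Our labels are a form of G\'acs--K\"orner common information \cite{GK73}. Section~\ref{sec:automata} iterates the copy construction of Zhang and Yeung \cite{ZY98}, as Mat\'u\v{s} did to obtain infinitely many inequalities \cite{Mat07}. Undecidability is known for conditional information inequalities \cite{Li23} and for membership in the closed entropy cone \cite{Yas25}. We need a linear error bound, so we do not use those results. A connection between entropy and a related extremal problem, set systems with restricted intersections, is developed in \cite{KT26}.

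\section{Predicates, Chains and Entropy}

A \emph{predicate} is a function $P:D^k\to\zo$ on a finite alphabet $D$. It is \emph{Boolean} if $D=\zo$. We call its $k$ arguments \emph{positions}. A \emph{constraint} places a variable in each position, and an \emph{instance} is a set of constraints with nonnegative weights. The value of an assignment is the total weight of the constraints it satisfies. An \emph{$\epsilon$-sparsifier} is a re-weighted sub-instance that preserves the value of every assignment within $1\pm\epsilon$. The notation $\tO$ hides factors polylogarithmic in the number $n$ of variables. Hidden constants may depend on $P$.

A \emph{chain} is a linearly ordered set of constraints in which each constraint $e$ has a \emph{witness}: an assignment $A_e$ that satisfies $e$ and no earlier constraint. An instance is \emph{non-redundant} if each constraint has an assignment satisfying it and no other. A sparsifier of a non-redundant instance with positive weights must keep every constraint. In the other direction we have the following.

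\begin{theorem}[{\cite[Theorem 1.3]{BG25}}]\label{thm:BG}
If every chain on $n$ variables has at most $m$ constraints, then every weighted instance on $n$ variables has an $\epsilon$-sparsifier with $O(m(k\log n)^6/\epsilon^2)$ constraints.
\end{theorem}

\begin{definition}
A predicate has \emph{exponent} $s$ if its chains have length $\tO(n^s)$ and, for every $s'<s$, it has non-redundant instances with $\Omega(n^{s'})$ constraints.
\end{definition}

Such a predicate has sparsifiers of size $\tO(n^s/\epsilon^2)$, and the worst-case size is $n^{s+o(1)}$ for every fixed $\epsilon\in(0,1)$.

\begin{observation}\label{obs:plus}
If a Boolean predicate $P(x)$ has exponent $s$, then $P(x)\wedge x'$ has exponent $s+1$.
\end{observation}

Indeed, the constraints of a chain that have a given last variable form a chain for $P$. Conversely, the product of a non-redundant instance with $n$ new variables is non-redundant.

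A witness says nothing about later constraints, so we need connected components that respect the order. The next lemma obtains them by the familiar doubling argument.

\begin{lemma}\label{lem:labels}
Let $m$ objects be linearly ordered, and let each have a set of \emph{ports}. Call two objects adjacent if they have a port in common. One can retain at least $m/(1+\log_2m)$ objects and label them so that:
\begin{enumerate}
\item adjacent retained objects have the same label;
\item retained objects $e<f$ with the same label are joined by a path of objects (not necessarily retained) that are all at most $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N(e)$ be the component of $e$ among the objects at most $e$. Retain the objects with $2^j\le|N(e)|<2^{j+1}$, for the most popular $j$. If $e<f$ and $N(e)$ meets $N(f)$, then $N(e)\subseteq N(f)$.

Meeting is transitive on retained objects. To see this, let $N(e)$ and $N(f)$ both meet $N(g)$. If one of them contains $N(g)$, they meet. Otherwise both lie inside $N(g)$, and they are too large to be disjoint. Use the equivalence classes as labels. Both properties follow, since for retained $e<f$ the labels agree exactly when $e\in N(f)$.
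\end{proof}

The \emph{entropy vector} of a finite family $X$ of finite random variables is the function $S\mapsto H(S)$ on subsets of $X$. We call $h$ \emph{entropic} if it is a nonnegative combination of entropy vectors. This covers conditional entropies and any base of logarithms. We call $h$ \emph{linear} if $h(S)=\frac1\sigma\dim\sum_{a\in S}V_a$ for an integer $\sigma\ge1$ and spaces $V_a$ of linear forms on a vector space over a finite field. Evaluating the forms at a uniform point shows that linear vectors are entropic. Direct sums multiply $\sigma$ by any integer, and field extensions leave $h$ unchanged.

\section{A Boolean Predicate for Every Configuration}\label{sec:boolean}

A \emph{configuration} consists of a finite set of \emph{attributes}, one of which is the \emph{output} $o$, and two families of sets of at most eight attributes, called \emph{small} and \emph{spanning}. All singletons are small. An entropic vector $h$ on the attributes is \emph{$\delta$-tight} if
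\[
 h(S)\le1+8\delta\quad\text{for small $S$},\qquad h(S)\ge2-\delta\quad\text{for spanning $S$}.
\]
A \emph{model} is a $0$-tight linear vector given by forms on $\F^{2\sigma}$, where $\sigma$ is its normalizing integer. The configuration has \emph{value $\theta$ with constant $\kappa\ge0$} if $h(o)\le\theta+\kappa\delta$ for every $\delta\ge0$ and every $\delta$-tight $h$, and there are models with $h(o)$ arbitrarily close to $\theta$.

\begin{theorem}\label{thm:boolean}
From a configuration and an integer $L$ one can compute a Boolean predicate with the following property. If the configuration has value $\theta\in[0,1)$ with constant $\kappa$, and $L\ge\kappa+4$, then the predicate has exponent $3L+\theta$.
\end{theorem}

The predicate has $L$ blocks, each contributing $3$ to the exponent, and one shared position $Z$ contributing $\theta$. Every block limits the contribution of $Z$. An instance that wants more from $Z$ must therefore be deficient in all the blocks at once.

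\begin{proof}
Each block has positions $M$, $G$ and $B$, a position $M_a$ for every attribute $a$, and a position $G_v$ for every small set $v$. These form the \emph{core} of the block. Each block also has a position $Y$, and there are two global positions $Z$ and $U$. A superscript indicates the block. Write $M_S=(M_a)_{a\in S}$ and $C=(M,M_o,G)$. The \emph{pairs of $v$} are $(M,G_v)$ and $(M_a,G_v)$ for $a\in v$. A group of positions is \emph{on} if all its bits are $1$. Consider three rules.
\begin{itemize}
\item[(R1)] In each block, if one pair of $v$ is on, then all pairs of $v$ are on.
\item[(R2)] In each block, the core is on whenever one of the following is on: $(M,G_v,G)$ for a small $v$; $(M,M_S)$ for a spanning $S$; or $(C,B)$.
\item[(R3)] $Y^i=B^i\wedge\neg Z$ for all $i$, and $U=B^1\wedge Z$.
\end{itemize}
Define $P(x)=1$ if and only if $x$ breaks a rule, or $Z$ and all $L$ cores are on.

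\paragraph{Lower bound.}
Take a model with $h(o)=\theta'$ over a large field $\F$. We attach to each core position a linear map on $\F^\sigma\oplus\F^{2\sigma}$, and identify maps with their spaces of forms. Let $M$ be the first projection. Let $M_a=M+\varphi_a$, where the coordinates of $\varphi_a:\F^{2\sigma}\to\F^\sigma$ span $V_a$. For small $v$, choose a space $L_v$ of dimension $2\sigma$ containing $M$ and all $M_a$ with $a\in v$. As the field is large, there is a $\sigma$-dimensional $G_v\subseteq L_v$ such that every pair of $v$ spans $L_v$. There is also a $\sigma$-dimensional $G$ complementary to every $L_v$. Then $C$ has rank $(2+\theta')\sigma$. Let $B$ be a complement of $C$, of rank $(1-\theta')\sigma$. Every group listed in (R2) now defines an injective map.

Create one constraint for every point of $(\F^{3\sigma})^L\times\F^{\theta'\sigma}$. The core maps of block $i$ act on the $i$-th factor, and $Z$ is the last projection. To $Y^i$ and $U$ attach the maps $(B^i,Z)$ and $(B^1,Z)$. The variable that a constraint places in a position is the name of the position together with the value of its map. All these maps have rank at most $\sigma$, so there are $O(|\F|^\sigma)$ variables.

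Given a constraint $e$, set a variable to $1$ when its value agrees with that of $e$. The exception is position $Y^i$, where we use $1$ when the $B^i$-part agrees and the $Z$-part does not. All rules then hold on every constraint, and only $e$ has $Z$ and all cores on. The instance is therefore non-redundant. Passing to extensions of $\F$ gives $\Omega(n^{3L+\theta'})$ constraints for all large $n$.

\paragraph{Upper bound: labels.}
Fix a chain on $n$ variables. The rules split into finitely many conditions on at most ten positions each. Suppose two constraints break the same condition under their own witnesses. They cannot have the same variables in its positions, since the later witness would then satisfy the earlier constraint. We discard these $O(n^{10})$ constraints; note that $3L>10$. For every remaining $r$, the witness $A_r$ obeys the rules on all constraints $e\le r$, and among these only $r$ has $Z$ and all cores on.

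For each block and each small $v$, apply Lemma~\ref{lem:labels}. A port is a pair of $v$ together with the two variables placed in it. Call the label $\ell_v$. Then apply the lemma once more in each block, with ports $(\ell_v,G)$ for small $v$ and $(M,M_S)$ for spanning $S$, and call the label $y$. Here and below, a position also denotes the variable that a constraint places there. Let $E$ be the set finally retained. We have lost only a polylogarithmic factor, and on $E$ each label is a function of each of its ports. Furthermore:
\begin{itemize}
\item[$(*)$] Let $e,f,r\in E$ with $e,f\le r$ and $y^i(e)=y^i(f)$. If $A_r$ turns on the $i$-th core of $e$, then it turns on the $i$-th core of $f$.
\end{itemize}
It suffices to check one step $g,g'$ of the path given by Lemma~\ref{lem:labels}. If $g$ and $g'$ share $(M,M_S)$, use (R2). If they share $(\ell_v,G)$, they are joined by a path of constraints at most $r$ in which neighbours share a pair of $v$. By (R1), all pairs of $v$ are on along this path. So $(M,G_v,G)$ is on in $g'$, and (R2) applies.

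\paragraph{Upper bound: one block.}
Choose $r\in E$ uniformly and take logarithms to base $n$, so that every position has entropy at most $1$. Consider block $i$ and omit superscripts. The label $y$ is a function of $(M,G_v,G)$, so $\delta_i:=3-H(y)$ is nonnegative. It is also a function of $(\ell_v,G)$, so $H(\ell_v)\ge2-\delta_i$. Since $\ell_v$ is a function of each pair of $v$, for $a\in v$ we get
\[
 H(M_a\mid M,G_v)\le H(M_a,G_v\mid\ell_v)\le\delta_i .
\]
Hence $H(M_v\mid M)\le1+8\delta_i$. For spanning $S$ we have $H(M_S\mid M)\ge H(y)-1=2-\delta_i$. Thus $S\mapsto H(M_S\mid M)$ is $\delta_i$-tight, and
\begin{equation}\label{eq:C}
 H(C^i)\le2+\theta+\kappa\delta_i .
\end{equation}
For $v=\{o\}$, the label $y$ is a function of each of the triples $(M,G_v,G)$ and $(M_o,G_v,G)$. Each has entropy at most $3$, and together they contain $C$. Therefore
\begin{equation}\label{eq:Cy}
 H(C^i\mid y^i)\le2\delta_i .
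\end{equation}

\paragraph{Upper bound: all blocks.}
Put $\mathbf y=(y^1,\dots,y^L)$, $\delta=\sum_i\delta_i$, $\pi=H(r\mid\mathbf y)$ and $x=\log_n|E|-3L$. Since $H(\mathbf y)\le3L-\delta$,
\begin{equation}\label{eq:pi}
 \pi\ge x+\delta .
\end{equation}
For $i=2,\dots,L$, independently given $r$, choose $e_i$ uniformly among the members of $E$ that are at most $r$ and have the same $(\mathbf y,C^i)$ as $r$. The average of $\ln1,\dots,\ln t$ is at least $\ln t-1$. So \eqref{eq:Cy} gives
\[
 H(e_i\mid r)\ge H(r\mid\mathbf y,C^i)-O(1/\log n)\ge\pi-2\delta_i-O(1/\log n).
\]
Let $Q_i$ be the variable $Y^i(e_i)$ if $e_i<r$, and the variable $B^i(r)$ if $e_i=r$, with a tag indicating the case. It takes at most $2n$ values.

If $e<f$ in $E$ have the same $\mathbf y$, then by $(*)$ the witness $A_f$ turns on all cores of $e$. It does not satisfy $e$, so it sets $Z(e)$ to $0$. By (R3) it sets $Y^i(e)$ to $1$, while it sets $Y^i(f)$ to $0$. This has two consequences. First, $A_r$ always sets $Q_i$ to $1$. Second, $r$ and $Q_i$ determine $e_i$. The latter gives
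\begin{equation}\label{eq:Q}
 I(r;Q_i)=H(Q_i)-H(e_i\mid r)\le1-\pi+2\delta_i+O(1/\log n).
\end{equation}

We claim that $C^1(r),\dots,C^L(r)$, $U(r)$ and $Q_2,\dots,Q_L$ together determine $r$. Suppose that an outcome $(r',e'_2,\dots,e'_L)$ with $r'<r$ gives the same data, and evaluate everything under $A_r$. Since $U(r')=U(r)$ is $1$, both $B^1(r')$ and $Z(r')$ are $1$. Also $C^1(r')$ is on, so the first core of $r'$ is on by (R2). Now let $i\ge2$. Since $Q_i$ is $1$, so is $B^i(e'_i)$, by (R3) or directly. Also $C^i(e'_i)=C^i(r')=C^i(r)$ is on. By (R2) the $i$-th core of $e'_i$ is on, and by $(*)$ so is that of $r'$. Thus $A_r$ satisfies the earlier constraint $r'$, a contradiction.

The $Q_i$ are independent given $r$, so $I(r;Q_2,\dots,Q_L)\le\sum_iI(r;Q_i)$. The claim, with \eqref{eq:C} and \eqref{eq:Q}, yields
\[
 3L+x\le\sum_{i=1}^LH(C^i)+1+\sum_{i=2}^LI(r;Q_i)
 \le3L+L\theta-(L-1)\pi+(\kappa+2)\delta+O(1/\log n).
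\]
Substituting \eqref{eq:pi} gives $Lx\le L\theta-(L-\kappa-3)\delta+O(1/\log n)$. Hence $|E|=O(n^{3L+\theta})$, and the chain has length $\tO(n^{3L+\theta})$.
\end{proof}

\section{From Inequalities to Configurations}\label{sec:transfer}

To obtain a fixed threshold $c_0$, we need configurations whose constant $\kappa$ does not grow with the inequality they encode. We first show that configurations can do arithmetic. An \emph{equation} is a condition
\[
 h(S_1)+h(S_2)+h(S_3)=1,
\]
where each $S_i$ has at most three attributes. The sets may be empty and may overlap.

\begin{lemma}\label{lem:equations}
Given finitely many equations, one can add attributes and choose small and spanning sets so that the following hold.
\begin{enumerate}
\item Every $\delta$-tight vector satisfies each equation up to $\kappa_1\delta$, where $\kappa_1$ is an absolute constant.
\item Every linear vector on $\F^{2\sigma}$ that satisfies the equations, and is at most $1$ on singletons, extends to a model over an extension of $\F$.
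\end{enumerate}
\end{lemma}

\begin{proof}
Consider three pairs of sets $(X_i,X'_i)$, $i=1,2,3$. A transversal is a union of one set from each pair. Declare the eight transversals small and the union of all six sets spanning. Under a $\delta$-tight vector, two opposite transversals each have entropy $1\pm O(\delta)$ and have mutual information $O(\delta)$. The sets $X_1$ and $X_2\cup X_3$ lie in opposite transversals, and so do $X_2$ and $X_3$. Hence $\sum_ih(X_i)=1\pm O(\delta)$. The same holds for every transversal, so $h(X_i)=h(X'_i)\pm O(\delta)$.

For each equation add attributes $a_i,b_i$ for $i=1,2,3$. Apply this gadget to the pairs $(\{a_i\},\{b_i\})$, and three more times with $\{a_i\}$ replaced by $S_i$ for a single $i$. Then $\sum_ih(b_i)=1\pm O(\delta)$ and $h(S_i)=h(b_i)\pm O(\delta)$. Every declared set has at most eight attributes. To extend a linear vector, let $a_i$ and $b_i$ be spaces of the same dimension as $S_i$, in general position over a large enough field.
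\end{proof}

\begin{theorem}\label{thm:transfer}
There is an absolute constant $c_0$ with the following property. Let $\Lambda,\Gamma$ be integer linear forms in the joint entropies of a finite family $X$, let $K\ge1$ be an integer, and let $\omega\in[0,K]$ be real. Suppose that
\begin{enumerate}
\item[(i)] $\Lambda(h)\le\omega\,\Gamma(h)$ for every entropic $h$;
\item[(ii)] there are linear vectors $h$ with $h(X)\le1$, $\Gamma(h)=1/K$ and $\Lambda(h)\ge0$ for which $\Lambda(h)$ is arbitrarily close to $\omega/K$.
\end{enumerate}
Then from $\Lambda,\Gamma,K$ and a rational $c\ge c_0$ one can compute a rational $\rho>0$, as small as desired, and a Boolean predicate with exponent $c+\rho\omega$.
\end{theorem}

\begin{proof}
The attributes will be $X$ and some auxiliary ones. A \emph{register} is an auxiliary attribute of which only its own entropy matters, and we identify it with this number. In a model it can be given any rational value in $[0,1]$, after enlarging $\sigma$. The constant $1$ is a register. With one extra register, two equations express $h(S)=h(S')$ or $h(S)+h(S')=h(S'')$, provided both sides are at most $1$. Repeated addition then expresses multiplication and division by a fixed integer.

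Let $\theta_0$ be the fractional part of $c$ and $q$ its denominator. For each nonempty $S\subseteq X$ we introduce an attribute $x_S$ representing $S$. Take $x_{\{a\}}=a$. For larger $S$, write $S=S'\cup\{a\}$ with $a\notin S'$ and impose
\[
 h(x_S)=h(x_{S'},a)=h(x_S,x_{S'},a).
\]
By induction, under a $\delta$-tight vector $x_S$ and $S$ determine each other up to entropy $O(\delta)$. The constant here depends on $X$.

Let $R$ be an integer larger than $q$ and than the sum of the absolute values of all coefficients of $\Lambda$ and $\Gamma$. Compute the positive and negative parts of $\Lambda/R$ and $\Gamma/R$ in registers, and impose $\Gamma/R=1/(KR)$. For a number $r\in\{0,1/q,\dots,(q-1)/q\}$ to be chosen below, compute $\Lambda/R$ and then $z=r+\Lambda/R$. On the vectors in (ii) all these numbers lie in $[0,1]$, because $0\le\Lambda/R<1/q$. By (i) and Lemma~\ref{lem:equations}, there is a computable $\kappa'$, valid for all $q$ choices of $r$, such that $\delta$-tightness implies
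\[
 z\le r+\frac{\omega}{KR}+\kappa'\delta .
\]

We now damp the error. Take any $D$ with $2^D\ge\kappa'$, and write $\theta_0=\sum_{j=1}^Db_j2^{-j}+2^{-D}r$ with $b_j\in\zo$ and $r$ as above. Put $z_D=z$ and impose $z_{j-1}=(b_j+z_j)/2$ for $j=D,\dots,1$. This reads $2z_{j-1}=z_j$ if $b_j=0$, and $2(1-z_{j-1})=1-z_j$ if $b_j=1$. Each step uses a bounded number of equations, so it has error at most $\kappa_2\delta$ for an absolute integer $\kappa_2$. Let the output be $z_0$, and put $\rho=1/(2^DKR)$. Later steps halve earlier errors, so
\[
 z_0\le\theta_0+\rho\omega+(1+2\kappa_2)\delta .
\]
By (ii) and Lemma~\ref{lem:equations}, there are models with $z_0$ arbitrarily close to $\theta_0+\rho\omega$, and this number is less than $1$. The configuration thus has value $\theta_0+\rho\omega$ with the absolute constant $\kappa=1+2\kappa_2$. Let $L=\kappa+4$ and $c_0=3L$. Apply Theorem~\ref{thm:boolean}, and then Observation~\ref{obs:plus} exactly $\lfloor c\rfloor-3L$ times.
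\end{proof}

\section{From Automata to Inequalities}\label{sec:automata}

Let $\Sigma$ be a finite alphabet and $\lambda$ the empty word. An \emph{integer automaton} consists of integer vectors $\alpha,\beta$ and integer matrices $M_a$ for $a\in\Sigma$. It computes $f(u)=\beta^{\mathsf T}M_u\alpha$, where $M_{u_1\cdots u_j}=M_{u_j}\cdots M_{u_1}$.

\begin{theorem}\label{thm:automata}
From an integer automaton one can compute an integer $N\ge2$ and data $X,\Lambda,\Gamma,K$ that satisfy the hypotheses of Theorem~\ref{thm:transfer} with
\[
 \omega=\sum_{u\in\Sigma^*}N^{-2|u|}\max\{f(u),0\}.
\]
\end{theorem}

The proof uses finitely many random variables to simulate an infinite linear system. A \emph{word system} has unknown functions $x_1,\dots,x_d:\Sigma^*\to\mathbb R_{\ge0}$ and finitely many relations with integer coefficients,
\[
 \sum_ic_ix_i(u)+\sum_{i,a}c_{i,a}x_i(au)=0\qquad\text{for all }u\in\Sigma^*.
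\]
The \emph{size} of a solution is $\sum_{i,u}(|u|+1)x_i(u)$. In this section all implied constants are computable from the system.

\begin{lemma}\label{lem:words}
From a word system one can compute a finite family $X$ and integer linear forms $\Delta,\Phi_1,\dots,\Phi_d$ in its joint entropies such that the following hold.
\begin{enumerate}
\item[(a)] For every entropy vector $h$ we have $\Delta(h)\ge0$. There are bounded nonnegative functions $x_i$ with $x_i(\lambda)=\Phi_i(h)$ that satisfy each relation at $u$ up to $O((|u|+1)\Delta(h))$.
\item[(b)] For every finitely supported rational solution there is a linear $h$ with $\Delta(h)=0$, $\Phi_i(h)=x_i(\lambda)$ and $h(X)=O(\text{size})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a\cdot x$ be the function with $(a\cdot x)(au)=x(u)$ that vanishes on words not starting with $a$. We may assume that every relation has one of the forms
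\[
 \sum_{i\in I}x_i=\sum_{i\in J}x_i\ \ (I\cap J=\emptyset),\qquad
 x_i=a\cdot x_{i'}\ \ (i\ne i'),\qquad
 x_i(u)=0\ \text{ for }u\ne\lambda .
\]
Indeed, for each unknown $x$ add unknowns $y_a,z_a,z$ with $z_a=a\cdot y_a$, with $z$ vanishing off $\lambda$, and with $x=z+\sum_az_a$. This forces $y_a(u)=x(au)$. Substitute $y_a$ into the original relations, and use equal copies of an unknown for repeated terms. Sizes and errors change by constant factors.

We first work with \emph{state} variables $\cU$, a second family $\cU^+$ having the same names and the same joint distribution as $\cU$, and \emph{link} variables $\cZ$. The requirement of equal distributions is removed at the end.

\paragraph{The forms.}
A \emph{track} consists of sets of state variables $T,E\subseteq F$ and sets of link variables $Z_a$ for $a\in\Sigma$. For each $i$ create a track $S_i$ on new variables: $F_i$ has three variables, two of which are $T_i$ and $E_i$, and each $Z_{i,a}$ is one variable. Put $\Phi_i=I(T_i;E_i)$. Let $\Delta$ be the sum of the following nonnegative quantities.
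\begin{enumerate}
\item $I(\cU;\cU^+)$ and $\sum_iH(F_i)-H(F_1,\dots,F_d)$, and for all $i,a$ the terms $H(Z_{i,a}\mid F_i,F_i^+)$ and $I(Z_{i,a};\cU^+)$.
\item For a relation $x_i=a\cdot x_{i'}$, add a state variable $G$ and a link variable $D$. Include $I(G;F_{i'})$, $I(D;G)$, $I(D;\cU^+)$, and the entropy of each of $G,T_{i'}^+,D$ given the other two. Let $aS_{i'}$ be the track obtained from $S_{i'}$ by adding $G$ to $F$, replacing $T$ by $G$, and adding $D$ to $Z_a$.
\item A relation of the first form gives two tracks, the componentwise unions of the $S_i$ over $I$ and over $J$. A relation of the second form gives the two tracks $S_i$ and $aS_{i'}$. For each such pair $S,S'$ add a state variable $C$. Include $I(C;F)$ and $I(C;F')$, and include
\[
 H(T\mid T',C),\qquad H(E\mid E',C),\qquad H(Z_b\mid Z'_b,C,C^+)\quad(b\in\Sigma),
\]
together with the same terms with $S$ and $S'$ exchanged.
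\item For a relation of the third form, include $H(Z_{i,a})$ for all $a$.
\end{enumerate}

\paragraph{Proof of (a).}
Form the stationary Markov chain in which $(\cU(t),\cU(t+1),\cZ(t))$ is distributed as $(\cU,\cU^+,\cZ)$, and the future depends on the past only through the current state. For a track $S$ and a word $u$ of length $j$, put
\[
 W_S(u)=\bigl(Z_{u_1}(0),\dots,Z_{u_j}(j-1),E(j)\bigr),\qquad x_S(u)=I\bigl(T(0);W_S(u)\bigr).
\]
Take $x_i=x_{S_i}$. Then $0\le x_i\le H(T_i)$ and $x_i(\lambda)=\Phi_i$.

We write $\approx$ for equality up to $O((j+1)\Delta)$, and use ``nearly independent'' and ``nearly determined'' in the same sense. By the Markov property, any sets $V_t$ of state variables satisfy
\begin{equation}\label{eq:indep}
 H(V_0(0),\dots,V_j(j))\ge\sum_tH(V_t)-j\Delta .
\end{equation}
So if $I(V;V')=O(\Delta)$, the histories $V(0,\dots,j)$ and $V'(0,\dots,j)$ are nearly independent. Also, in each of our tracks the history $\mathbf F=F(0,\dots,j)$ nearly determines $T(0)$ and $W_S(u)$.

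It follows that a union of distinct tracks $S_i$ has $x_S\approx\sum_ix_i$. It also follows that a pair of tracks in item 3 satisfies
\[
 x_S(u)\approx I\bigl(T(0);W_S(u)\mid C(0,\dots,j)\bigr)
 \approx I\bigl(T'(0);W_{S'}(u)\mid C(0,\dots,j)\bigr)\approx x_{S'}(u).
\]
This proves the relations of the first form. For the third form, if $j\ge1$ then $x_i(u)\approx I(T_i(0);E_i(j))\approx0$.

For the second form it remains to show that $x_{aS}\approx a\cdot x_S$, where $S=S_{i'}$. By \eqref{eq:indep}, the variables $\mathbf F,G(0),\dots,G(j)$ are nearly mutually independent. Given $\mathbf F$, each $D(t)$ with $t<j$ nearly determines $G(t)$, and $H(D)\le H(G)+O(\Delta)$. Hence $\mathbf F,G(0),D(1),\dots,D(j-1)$ are nearly mutually independent, and for $j\ge1$ so are $\mathbf F$ and $D(0)$.

If a word does not start with $a$, its test $W_{aS}$ is nearly determined by $\mathbf F,D(1),\dots,D(j-1)$, so $x_{aS}\approx0$ on it. For a word $au$ of length $j$, the test consists of $D(0)$, some later $D(t)$, and $A=(Z_a(0),W')$, where $W'$ is $W_S(u)$ shifted by one step. The later $D(t)$ are nearly independent of $(G(0),\mathbf F)$, which nearly determines everything else, so they can be dropped. Then
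\begin{align*}
 x_{aS}(au)&\approx I(G(0);D(0),A)\approx I(G(0);A\mid D(0))\approx I(T(1);A\mid D(0))\\
 &\approx I(T(1);A)\approx I(T(1);W')=x_S(u).
\end{align*}
The step dropping $Z_a(0)$ uses $I(Z_a(0);T(1),W')\le I(Z_a;\cU^+)$, which is the Markov property.

\paragraph{Proof of (b).}
Scale the solution to be integral. For each $i$ and $u$ take $x_i(u)$ disjoint \emph{paths}, each with coordinates $0,\dots,|u|$. For each variable $G$ take as many new coordinates as the corresponding $T_{i'}$ will have. Let $\xi,\xi^+$ be independent uniform vectors over $\F_2$ on all these coordinates. State variables are functions of $\xi$, and their $+$ versions are the same functions of $\xi^+$.

Let $F_i$ consist of all coordinates of the paths of $x_i$. Let $T_i$ list their first coordinates and $E_i$ their last. Let $Z_{i,a}$ list the differences $\xi[p-1]-\xi^+[p]$, over these paths and all $p$ with $u_p=a$. Let $G$ list its own coordinates, and put $D=G-T_{i'}^+$. The track $aS_{i'}$ is then this same construction for the function $a\cdot x_{i'}$. The two tracks of each pair in item 3 are therefore isomorphic and use disjoint coordinates. Let $C=F-F'$, coordinatewise under the isomorphism. Every term of $\Delta$ vanishes, $\Phi_i=x_i(\lambda)$, and the number of coordinates is $O(\text{size})$. Finally, undo the scaling.

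\paragraph{Removing the requirement of equal distributions.}
Let $X$ consist of two families $\cU^0,\cU^1$ with the state names and two families $\cZ^{01},\cZ^{10}$ with the link names. Given any distribution on $X$, take an independent copy, marked by tildes, and define
\[
 U=(U^0,\tilde U^1),\qquad U^+=(\tilde U^0,U^1),\qquad Z=(Z^{01},\tilde Z^{10})
\]
for each state name $U$ and link name $Z$. Now $\cU$ and $\cU^+$ have the same distribution. Each joint entropy of the new variables is a sum of two entries of $h$, so $\Delta$ and $\Phi_i$ become integer forms in $h$, and (a) holds. For (b), take $U^0=U(\xi)$, $U^1=U(\xi^+)$, $Z^{01}=Z(\xi,\xi^+)$ and $Z^{10}=Z(\xi^+,\xi)$. This doubles all the entropies computed above, and we divide by two.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:automata}]
Let $N\ge2|\Sigma|\max\{1,\max_a\|M_a\|_\infty\}$. Consider nonnegative functions $g,w$ and a vector-valued function $x$ subject to
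\[
 w(u)\le g(u),\qquad Ng(au)\le g(u),\qquad Nx(u)=Nw(u)\alpha+\sum_aM_ax(au).
\]
This becomes a word system once we add slack unknowns and write each coordinate of $x$ as a difference of nonnegative unknowns. Apply Lemma~\ref{lem:words}. Let $\Gamma$ be the form for $g(\lambda)$, and let $\Lambda_0$ be the form for $\beta^{\mathsf T}x(\lambda)$.

For any entropy vector, part (a) gives $0\le w(u)\le N^{-|u|}\Gamma+O((|u|+1)\Delta)$. Unroll the last relation. Since $x$ is bounded and $\sum_{|u|=j}N^{-j}\|M_u\|_\infty\le2^{-j}$, the remainder tends to zero and the errors are summable. Thus
\[
 \Lambda_0\le\sum_uN^{-|u|}w(u)f(u)+O(\Delta)\le\omega\Gamma+\kappa\Delta
\]
for a computable integer $\kappa$. So $\Lambda=\Lambda_0-\kappa\Delta$ satisfies (i) on entropy vectors, and hence on their nonnegative combinations.

For (ii), fix $J$. Let $g(u)=N^{-|u|}$ for $|u|\le J$ and $g(u)=0$ otherwise. Let $w(u)=g(u)$ if $f(u)>0$ and $w(u)=0$ otherwise. Put $x(u)=\sum_vN^{-|v|}w(vu)M_v\alpha$. This is a finitely supported rational solution. Its entries at $u$ are $O(N^{-|u|})$, so its size is bounded independently of $J$. Part (b) gives a linear vector with $\Gamma=1$, with $\Lambda$ equal to the part of the sum $\omega$ over $|u|\le J$, and with $h(X)\le K$ for a computable integer $K$. Increase $K$ to at least $2\|\beta\|_1\|\alpha\|_\infty\ge\omega$, and divide the vector by $K$.
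\end{proof}

\section{Undecidability and Applications}

We can now combine Theorems~\ref{thm:transfer} and~\ref{thm:automata} into our main theorem.

\begin{theorem}\label{thm:main}
There is an absolute constant $c_0$ such that the following hold for every rational $c\ge c_0$.
\begin{enumerate}
\item No algorithm, given a Boolean predicate promised to have an exponent $s\ge c$, decides whether $s=c$. In particular, it is undecidable whether a Boolean predicate admits sparsifiers of size $\tO(n^c/\epsilon^2)$.
\item Some Boolean predicate has exponent exactly $c$.
\item For every $\eta>0$, some Boolean predicate has a transcendental exponent in $(c,c+\eta)$.
\end{enumerate}
\end{theorem}

\begin{proof}
From an automaton for $f$ we can compute a Boolean predicate with exponent $c+\rho\omega$. Here $\omega\ge0$, and $\omega=0$ exactly when $f\le0$ everywhere. Taking $f=0$ proves part 2. For the other parts, note that the functions computed by integer automata are effectively closed under sums, differences and products, by direct sums and Kronecker products.

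For part 1 we use the classical reduction from Post's correspondence problem \cite{Post46,Paz71}. Given morphisms $\phi,\psi:\Sigma^*\to\{1,2\}^*$, it is undecidable whether $\phi(u)=\psi(u)$ for some nonempty $u$. Let $\nu$ read a word over $\{1,2\}$ as a number in base $3$. This map is injective, and $\nu\circ\phi$ and $\nu\circ\psi$ are computed by $2\times2$ matrices. The function
\[
 f(u)=1-\bigl(\nu(\phi(u))-\nu(\psi(u))\bigr)^2-[u=\lambda]
\]
is positive exactly on the solutions.

For part 3 let $\Sigma=\{a,b\}$, write $|u|_a$ and $|u|_b$ for the letter counts, and take
\[
 f(u)=[u\in a^*b^*]\cdot\bigl(1-(2^{|u|_a}-|u|_b)^2\bigr).
\]
Then $\omega=\sum_{j\ge0}N^{-2(j+2^j)}$, which is irrational because its base-$N$ expansion is not eventually periodic. Its partial sums give infinitely many integer pairs $p,t$ with $|\omega-p/N^t|<N^{-3t/2}$. Ridout's theorem \cite{Rid57} says that an algebraic irrational has only finitely many such approximations. So $\omega$ is transcendental, and it remains to choose $\rho<\eta/\omega$.
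\end{proof}

\begin{remark}
The same exponents govern deterministic sketches of unweighted instances. The $2^m$ sub-instances of a non-redundant instance need distinct sketches, so $\Omega(m)$ bits are required. Conversely, nonzero values are at least $1$, so the weights of a sparsifier can be rounded down to $O(\log(n/\epsilon))$ bits each at an additional relative error of $\epsilon$.
\end{remark}

With a larger alphabet, an exponent can be moved toward $1$. The next construction uses projections in the manner of \cite{BGJLW26}.

\begin{lemma}\label{lem:shrink}
Let $P$ be a Boolean predicate with exponent $s>1$, and let $0\le b<a\le1$ be rationals with $as\ge1$. From $P,a,b$ one can compute a predicate $P'$ over a finite alphabet with exponent
\[
 e(s)=1+\frac{(1-b)(s-1)}{as-b}.
\]
\end{lemma}

\begin{proof}
Choose $t\ge1$ with $at$ and $bt$ integral. A letter consists of $k$ \emph{inner} bits, where $k$ is the arity of $P$, and $t$ \emph{pad} bits. For each inner bit and each set $I$ of $at$ pad bits, $P'$ has a position that reads these bits of its letter. For each set $J$ of $bt$ pad bits, it has a position that reads $J$ and all inner bits. The predicate $P'$ is satisfied if two positions disagree on a bit. If they all agree, it is satisfied exactly when all pad bits are $1$ and the inner bits satisfy $P$.

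For the lower bound, let $1<s'<s$, $\zeta=(s'-1)/(as'-b)$ and $\tau=1-b\zeta$, so that $a\zeta+\tau/s'=1$. Take a non-redundant instance of $P$ with $O(n^{\tau/s'})$ variables and $\Theta(n^\tau)$ constraints. Pair each constraint with each $z\in[\lceil n^{\zeta/t}\rceil]^t$. The new variables are named by a position together with (old variable, $z_I$) or (old constraint, $z_J$), so there are $O(n)$ of them. To isolate a pair, fill the inner bits from the assignment isolating its old constraint, and let the pad bits indicate agreement with its $z$. This gives $\Omega(n^{\zeta+\tau})=\Omega(n^{e(s')})$ non-redundant constraints.

For the upper bound, fix a chain. For each bit, let the ports of a constraint be its (position, variable) pairs whose position reads that bit. A constraint whose own witness disagrees on this bit must connect two ports not connected by earlier constraints. There are $O(n)$ such constraints, and we discard them. Apply Lemma~\ref{lem:labels} for each bit. Every position that reads a bit now determines its label, and the witness of $r$ gives the bit equal values on retained constraints at most $r$ with equal labels. So the constraints with a fixed vector $z$ of pad labels form a chain for $P$, whose variables are the pairs (inner bit, label).

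Choose a retained constraint $r$ uniformly, take logarithms to base $n$, and let $\zeta=H(z)$. By Shearer's inequality \cite{CGFS86} there are $I,J$ with $H(z_I)\ge a\zeta$ and $H(z_J)\ge b\zeta$. Let $\nu(z_I)$ count the pairs (inner bit, label) that occur with $z_I$. These counts sum to at most $kn$, so by Jensen's inequality the expectation of $\log_n\nu(z_I)$ is at most $\log_n(kn)-H(z_I)$. Therefore
\[
 H(r\mid z)\le s(1-a\zeta)+O(\log\log n/\log n).
\]
Given $z$, the inner labels determine $r$, and one position determines both them and $z_J$. Hence also $H(r\mid z)\le1-b\zeta$. Finally, $\min\{\zeta+s(1-a\zeta),\,1+(1-b)\zeta\}\le e(s)$, because the first expression is nonincreasing in $\zeta$, the second is increasing, and they cross at height $e(s)$.
\end{proof}

\begin{theorem}\label{thm:alphabets}
For every rational $c>1$, it is undecidable whether a given predicate over a finite alphabet admits sparsifiers of size $\tO(n^c/\epsilon^2)$, even under the promise that it has an exponent $s\ge c$.
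\end{theorem}

\begin{proof}
Fix an integer $q\ge\max\{c_0,c\}$, with $q>1/(2-c)$ if $c<2$. If $c\ge2$, take $b=0$ and $a=\frac{q-1}{q(c-1)}$. If $c<2$, take $a=1$ and $b=\frac{q(2-c)-1}{q-c}$. In both cases $0\le b<a\le1$, $aq\ge1$ and $e(q)=c$. The function $e$ is strictly increasing. Apply Lemma~\ref{lem:shrink} to the predicates of Theorem~\ref{thm:main} for the threshold $q$.
\end{proof}

\section{Further Directions}

Our results leave room for classifications of restricted families, and suggest where to look for them.

\subsection{Small exponents}
The constant $c_0$ is large and we have not optimized it. Our method cannot bring it near $1$, since each block already contributes $3$ to the exponent. Is it decidable whether a Boolean predicate has sparsifiers of size $\tO(n^2/\epsilon^2)$? The near-linear case $c=1$ is not covered by Theorem~\ref{thm:alphabets} either.

\subsection{Bounded arity}
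There are finitely many Boolean predicates of each arity, so Theorem~\ref{thm:main} necessarily uses unbounded arity. What is the least arity at which a Boolean predicate has an irrational exponent? Does undecidability persist for a fixed arity when the alphabet is part of the input?

\subsection{Approximating the exponent}
The exponents constructed here can be computed to any prescribed accuracy. Only the exact comparison with a threshold is undecidable. Our methods do not decide whether the exponent of an arbitrary Boolean predicate can be approximated by an algorithm.

\end{document}
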